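\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{T}{Theorem}[section]
\newtheorem{Cor}[T]{Corollary}
\newtheorem{TL}[T]{Lemma}
\newtheorem{Prop}[T]{Proposition}
\theoremstyle{definition}
\newtheorem{D}[T]{Definition}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\ov}[1]{\overline{#1}}

\title{Numerical equivalence and the determinant of the cohomology:\\ A criterion for the standard conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Virtual categories and determinant functors were introduced by Deligne \cite{det}, and developed by Eriksson \cite{Eriksson}, in order to retain information that disappears in a Grothendieck group or a Chow group. Their application to the Riemann--Roch formula has been pursued in \cite{EF}. The present article takes up the same kind of question for numerical equivalence. We show that the determinant functors $\det H^i$, or merely their ranks, descend to numerical motives if and only if Grothendieck's standard conjecture of Lefschetz type holds.

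Over the complex numbers the result reads as follows (Corollary \ref{cor:zero}). The statements below, each asserted for all smooth projective $X$, are equivalent.
\begin{enumerate}
\item Homological and numerical equivalence coincide on $X$, and the Lefschetz and K\"unneth standard conjectures hold for $X$.
\item A numerically trivial self-correspondence of $X$ of degree zero acts nilpotently on cohomology.
\item A numerically trivial cycle on $X$ stays numerically trivial when reduced to a finite field.
\item The groups $N^*$ of cycles modulo numerical equivalence satisfy
$$\limsup_{r\to\infty}\ \big(\dim N^*(X^r)\big)^{1/r}=\sum_i b_i(X).$$
\end{enumerate}
Statement (3) does not mention cohomology. Statement (4) shows that any failure of the standard conjectures forces an exponentially large failure on the powers of some variety. In positive characteristic, each of (2), (3) and (4) implies the Lefschetz standard conjecture for $\ell$-adic cohomology.

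These are implications between conjectures, and none of the four statements is proved here. The argument also uses its hypothesis for auxiliary varieties over transcendental extensions of the ground field. It therefore gives no unconditional result over $\ov{\bb F}_p$, where (2) is known.

The main difficulty is that (2) does not assert the existence of any cycle. Jannsen \cite{Jannsen} showed that it follows from the algebraicity of the K\"unneth projectors, and the sum of the even ones suffices. The converse cannot be formal: the representations of the supergroup $\op{OSp}(1|2)$ form a semisimple tensor category, in which the even part of an object need not be a direct summand. We combine the structure of such categories with the monodromy of a pencil of elliptic curves to produce one projector on one auxiliary variety. The vanishing of a height pairing then converts this projector into the inverse of the Lefschetz operator.

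Section \ref{sec:motives} gives several forms of the hypothesis. Section \ref{sec:rigidity} proves a rigidity property of indecomposable motives (Proposition \ref{prop:rigidity}), and Section \ref{sec:operations} contains two lemmas on correspondences in families. The main result is Theorem \ref{thm:main}. An appendix recalls what is needed about the Lefschetz operator.

The classical implications between the standard conjectures are in Kleiman \cite{Kleiman}. Smirnov \cite{Smirnov} proved, in any characteristic, that equality of homological and numerical equivalence implies the Lefschetz conjecture; Theorem \ref{thm:main} replaces equality by nilpotence. The nilpotence condition was studied for general tensor categories by Andr\'e and Kahn \cite{AK}. Ram\'on Mar\'{\i} \cite{RM} used relative K\"unneth projectors of a Lefschetz pencil to attack the Lefschetz conjecture by induction on the dimension. That method leaves open the inversion of $H^{n-1}(X)\to H^{n+1}(X)$, for $n=\dim X$, which is the step treated here. The pairing in Lemma \ref{lem:height} is an instance of Beilinson's geometric height pairing \cite{Beilinson}. Lemma \ref{lem:super}(b) is known from the theory of linearly reductive supergroups, cf.\ \cite{Sherman}.

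\section{Numerical motives and determinant functors}\label{sec:motives}

\subsection{Conventions}

Fix a characteristic $p\ge 0$ and a prime $\ell\neq p$, and put $F=\ov{\bb Q}_\ell$. A \emph{ground field} is an algebraically closed field of characteristic $p$. A \emph{variety} is a smooth projective equidimensional scheme over a ground field, not necessarily connected. We write $H(X)$ for \'etale cohomology with coefficients in $F$ and $\langle\ ,\ \rangle$ for the Poincar\'e pairing. Tate twists in cohomology are trivialized.

A \emph{correspondence} from $X$ to $Y$ is a cycle of pure codimension on $X\times Y$ with coefficients in $F$, usually identified with the operator $H(X)\to H(Y)$ it induces. It is \emph{rational} if its coefficients lie in $\bb Q$, and has \emph{degree zero} if its codimension is $\dim X$. The group $N^*(X)$ of rational cycles modulo numerical equivalence is finite-dimensional. Its analogue with coefficients in $F$ is $N^*(X)\otimes F$, so the numerically trivial cycles are spanned by the rational ones. An extension of the ground field changes neither $H(X)$, nor the set of cycle classes in it, nor $N^*(X)$.

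Let $\mc M(k)$ be the category of homological motives over $k$ with coefficients in $F$, and $h(X)$ the contravariant motive of $X$. Cohomology is a faithful tensor functor from $\mc M(k)$ to graded vector spaces with the Koszul sign rule. The numerically trivial morphisms form a tensor ideal. We denote by $\ov M$ the numerical motive of $M$. By \cite{Jannsen}, numerical motives with coefficients in $\bb Q$ or $F$ form a semisimple abelian category.

\subsection{The nilpotence condition}

\begin{D}
A ground field $k$ satisfies \emph{condition} (N) if, for every variety $X$ over $k$, every numerically trivial rational self-correspondence of degree zero acts nilpotently on $H(X)$.
\end{D}

Give the categories of motives their split exact structures. Then $$M\mapsto(\det H^i(M),\dim H^i(M))$$ is a determinant functor on $\mc M(k)$ with values in graded lines.

\begin{Prop}\label{prop:N}
The following are equivalent for a ground field $k$.
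\begin{description}
\item[(a)] Condition {\rm (N)} holds.
\item[(b)] All numerically trivial endomorphisms in $\mc M(k)$ are nilpotent.
\item[(c)] The determinant functors $\det H^i$ factor through numerical motives.
\item[(d)] If $M\in\mc M(k)$ and $\ov M=0$, then $M=0$.
\item[(e)] For all $X$ one has $\limsup_r(\dim N^*(X^r))^{1/r}=\dim H(X)$.
\end{description}
They imply that $M\mapsto\ov M$ is bijective on isomorphism classes and takes indecomposable objects to simple ones.
\end{Prop}

\begin{proof}
Assume (a). A product of numerically trivial rational self-correspondences has trace zero on $H(X)$. By linearity, all positive powers of a numerically trivial endomorphism of $h(X)$ have trace zero, so it is nilpotent. Every motive is a summand of a twist of some $h(X)$, and (b) follows.

Assume (b). Idempotents and isomorphisms lift modulo nil ideals, which gives the last assertion. Two lifts of an isomorphism differ by a unipotent automorphism, and thus induce the same map on $\det H^i$. This gives (c). Looking at the grading of the lines, we see that (c) implies (d). Next, an ideal of a finite-dimensional algebra containing a non-nilpotent element contains a non-zero idempotent. Hence (d) implies (a).

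Put $b=\dim H(X)$. If $h(X)=M\oplus M'$ with $\ov M=0$, then
$$\dim N^*(X^r)\le(\dim H(M'))^r.$$
So the limit in (e) is at most $b$, and (e) implies (d).

Finally assume (b), and let $A_r$ be the image of $F[\mathfrak S_r]$ in $\op{End}h(X^r)$. It is semisimple, so it meets a nil ideal trivially. Therefore $\dim N^*(X^{2r})\ge\dim A_r$. The commutant $A_r'$ of $A_r$ in $\op{End}H(X)^{\otimes r}$ is the $r$-th symmetric power of the super vector space $\op{End}H(X)$, and has dimension at most $(r+1)^{b^2}$. The Cauchy--Schwarz inequality, applied to the isotypic decomposition of $H(X)^{\otimes r}$, gives $\dim A_r\cdot\dim A'_r\ge b^{2r}$. This proves (e).
\end{proof}

\section{Rigidity of indecomposable motives}\label{sec:rigidity}

\subsection{Supergroups with semisimple representations}

We use Deligne's theorem (\cite{tens}, Th\'eor\`eme 0.6). Consider an $F$-linear rigid abelian symmetric tensor category with $\op{End}(1)=F$, generated by one object, in which every object is killed by some Schur functor. The theorem says that it is equivalent to a category $\op{Rep}(G,z)$. Here $G$ is an affine algebraic supergroup, and $z\in G(F)$ has square $1$ and induces the parity automorphism of $G$. The objects are the finite-dimensional super representations on which $z$ acts by parity. The generator corresponds to a faithful representation. We write $G_{\rm ev}$ for the underlying algebraic group and $\mathfrak g_{\rm odd}$ for the odd part of the Lie superalgebra.

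\begin{TL}\label{lem:super}
Suppose that $\op{Rep}(G,z)$ is semisimple.
\begin{description}
\item[(a)] Every ring homomorphism $\chi:K_0(\op{Rep}(G,z))\to F$ is the supertrace of a semisimple element of $G(F)$.
\item[(b)] If $x\in\mathfrak g_{\rm odd}$ and $[x,x]=0$, then $x=0$.
\end{description}
\end{TL}

\begin{proof}
A finite-dimensional representation of $G$ is the sum of an object of $\op{Rep}(G,z)$ and the parity shift of another. Hence all representations of $G$ are semisimple.

(a) We have $\mc O(G)=\bigoplus U^\vee\otimes U$, the sum running over the simple objects of $\op{Rep}(G,z)$. Supercharacters therefore identify $K_0\otimes F$ with the ring $\mc O(G)^G$ of conjugation invariants. The projection $\mc O(G)\to\mc O(G)^G$ is $\mc O(G)^G$-linear. So the kernel of $\chi:\mc O(G)^G\to F$ generates a proper ideal of $\mc O(G)$, which vanishes at some point of $G(F)$. The semisimple part of this point has the required supertraces.

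(b) Suppose $x\ne0$. It defines an odd left invariant derivation $\partial$ of $\mc O(G)$, which vanishes at no point and satisfies $\partial^2=0$. We can thus write $\sum a_i\,\partial f_i=1$ with $a_i$ even and $f_i$ odd. Put $f=\sum a_if_i$. Then $u=\partial f=1+\sum(\partial a_i)f_i$ differs from $1$ by a nilpotent element, and $\partial u=0$. Hence $\partial(u^{-1}f)=1$. This is impossible, since the constants are a direct summand of $\mc O(G)$ under right translations.
\end{proof}

\subsection{Cocharacters}

A cocharacter $\mu:\bb G_m\to\op{GL}(H(M))$ will be called \emph{admissible} if it preserves degrees and commutes with all morphisms between the motives $M^{\otimes r}\otimes(M^\vee)^{\otimes s}$.

\begin{Prop}[Rigidity]\label{prop:rigidity}
Assume {\rm (N)} over $k$. Let $M\in\mc M(k)$ be indecomposable, with cohomology in degrees $m-1$, $m$, $m+1$ only, and with $H^{m-1}(M)\oplus H^{m+1}(M)\neq0$. An admissible cocharacter $\mu$ that is trivial on $H^{m-1}(M)\oplus H^{m+1}(M)$ is trivial on $H(M)$.
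\end{Prop}

\begin{proof}
Let $\mc A$ be the rigid pseudo-abelian tensor subcategory generated by $M$, and $\ov{\mc A}$ its quotient by numerical equivalence. By Proposition \ref{prop:N}, $\ov{\mc A}$ is semisimple abelian and $K_0(\mc A)=K_0(\ov{\mc A})$.

A Schur functor kills a super vector space of dimension $(a|b)$ exactly when its diagram contains the rectangle with $a+1$ rows and $b+1$ columns (\cite{tens}, Corollaire 1.9). Since $H$ is faithful, Deligne's theorem applies and $\ov{\mc A}=\op{Rep}(G,z)$. Let $U$ be the faithful simple representation corresponding to $\ov M$. Every Schur functor that kills $H(M)$ kills $U$, so
\begin{equation}\label{eq:dim}
\dim U_{\rm even}\le\dim H^{\rm even}(M),\qquad \dim U_{\rm odd}\le\dim H^{\rm odd}(M).
\end{equation}

We first transport the grading and $\mu$ to $G$. Choose multiplicatively independent $\alpha,\beta\in F^*$, and let $g$ act on $H^j(M)$ by $\alpha^j\mu(\beta)$. It extends to a tensor automorphism of $H$ on $\mc A$, so its supertrace is a ring homomorphism $K_0(\mc A)\to F$. By Lemma \ref{lem:super}(a), this is also the supertrace of a semisimple element $g'\in G(F)$. Evaluating on the Adams operations $\Psi^r[M]$, which are polynomials in the exterior powers of $M$, gives
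$$\op{str}(g'^{\,r}\mid U)=\op{str}(g^r\mid H(M))\qquad(r\ge1).$$
Thus each non-zero scalar has the same multiplicity, even minus odd, as an eigenvalue of $g'$ and of $g$. No eigenvalue of $g$ occurs in both parities. By (\ref{eq:dim}), $g$ and $g'$ have the same eigenvalues in each parity, with the same multiplicities.

The element $(\alpha,\beta)$ generates a dense subgroup of $\bb G_m^2$. Taking the closure of the group generated by $g'$, we obtain commuting cocharacters $w,\mu'$ of $G_{\rm ev}$ whose weights on $U$ are those of the grading and of $\mu$ on $H(M)$. In particular $U=U_{m-1}\oplus U_m\oplus U_{m+1}$ under $w$. The space $U'=U_{m-1}\oplus U_{m+1}$ is one of the two parity components of $U$. It is non-zero, and $\mu'$ acts trivially on it. It suffices to prove that $\mu'$ is trivial.

Let $x\in\mathfrak g_{\rm odd}\subset\op{End}U$ be a non-zero weight vector for $(w,\mu')$, of weight $(d,c)$. Then $d=\pm1$. The operator $x^2$ maps $U_{m-d}$ to $U_{m+d}$ and kills the other two summands, so it commutes with $\mu'$. It has $\mu'$-weight $2c$, and it is non-zero by Lemma \ref{lem:super}(b). Hence $c=0$, and $\mu'$ centralizes $\mathfrak g_{\rm odd}$.

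Let $J$ be the normal subgroup of $G_{\rm ev}$ generated by the conjugates of the image of $\mu'$. It centralizes $\mathfrak g_{\rm odd}$ and acts trivially on $U'$. The space $U^J$ is therefore non-zero and stable under $G_{\rm ev}$ and $\mathfrak g_{\rm odd}$. It is a subrepresentation of $U$, so it equals $U$.
\end{proof}

\section{Some operations on correspondences}\label{sec:operations}

The results of this section do not use condition (N).

\subsection{Generic linear sections}

Let $X$ be a product of connected varieties of positive dimension over $k$, each embedded in a projective space. Let $k_1\supset k$ be a ground field. A \emph{linear section generic over $k$} is a non-empty subvariety $\iota:Z\to X_{k_1}$ cut out by finitely many hyperplanes, each pulled back from one factor. We require that these hyperplanes together define a point over the generic point of the corresponding product $P$ of dual projective spaces over $k$.

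\begin{TL}\label{lem:generic}
Let $A$ be a variety over $k$, and $\gamma$ a correspondence from $A_{k_1}$ to such a $Z$. There is a correspondence $u$ from $A$ to $X$, defined over $k$ and of the same codimension as $\gamma$, such that
$$\iota_*\gamma=\iota_*\iota^*u.$$
If $\gamma$ is rational, $u$ can be taken rational.
\end{TL}

\begin{proof}
Let $\mc Z\subset X\times P$ be the universal linear section. The cycle $\gamma$ spreads out to a cycle $\Gamma$ on $A\times\mc Z_T$, where $T$ is a smooth connected $k$-scheme of finite type, $T\to P$ is dominant and $\mc Z_T\to T$ is smooth. Push $\Gamma$ forward to $A\times X\times T$. The K\"unneth component of its class in $H(A\times X)\otimes H^0(T)$ is the class of $\iota_*\gamma$.

This component is unchanged when $T$ is replaced by a smooth connected locally closed subscheme. We may thus assume that $T$ is finite, of some degree $d$, over a dense open $P_0\subset P$ above which $\mc Z$ is smooth. Push $\Gamma$ forward to $A\times\mc Z_{P_0}$ and let $\Gamma'$ be its closure in $A\times\mc Z$. For $x\in P_0(k)$, with fibre $\iota_x:Z_x\to X$, the projection formula gives
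$$\iota_{x*}\big(\Gamma'|_{A\times Z_x}\big)=d\,\iota_*\gamma .$$

Now $\mc Z\to X$ is a fibre product of projective bundles, whose relative hyperplane classes come from $P$. Hence in the Chow ring $\Gamma'$ is the pullback of a cycle $u_0$ on $A\times X$, plus multiples of these classes. They vanish on $Z_x$, so $\Gamma'|_{A\times Z_x}=\iota_x^*u_0$. Since $\iota_{x*}\iota_x^*=\iota_*\iota^*$, we can take $u=u_0/d$.
\end{proof}

\subsection{Relative correspondences and heights}

Let $\psi:W\to B$ be a proper flat morphism of smooth schemes. A cycle of dimension $\dim W$ on $W\times_BW$ defines an endomorphism of $R\psi_*F$, which induces the usual operator on $H(W)$; see \cite{CH}. This construction is compatible with external products. It is also compatible with base change $B'\to B$ when $B'$ and $W\times_BB'$ are smooth, the cycle being pulled back by the refined Gysin map.

Let $\phi:S\to\bb P^1$ be a smooth projective surface over $k$, fibred in irreducible curves, with smooth generic fibre $C$ over $K=k(\bb P^1)$. Let $W\to S$ be a surjective morphism from a connected variety. Suppose that the composite $\psi:W\to\bb P^1$ has smooth generic fibre $V$. Write $\Phi$ for the class of a fibre, and omit pullbacks from the notation.

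\begin{TL}\label{lem:height}
Let $\varepsilon$ be a self-correspondence of $V$ of degree zero, defined over $K$, and let $\Pi$ be its closure in $W\times_{\bb P^1}W$. Let $a,b\in H(W)$.
\begin{description}
\item[(a)] $\Pi(\Phi a)=i_*\varepsilon(a|_V)$, where $i$ is the inclusion of a general fibre.
\item[(b)] Suppose that $\varepsilon(y\cdot a|_V)=0$ for all $y\in H^1(C_{\ov K})$. If $\delta,\delta'$ are divisor classes on $S$ of degree zero on the fibres, then
$$\langle\Pi(\delta a),\delta'b\rangle=0.$$
\end{description}
\end{TL}

\begin{proof}
Part (a) is the projection formula, since $\Pi\cdot\Phi$ is the specialization of $\varepsilon$ to a fibre.

For (b), choose a dense affine open $B\subset\bb P^1$ over which $\phi$ and $\psi$ are smooth. The Leray spectral sequences over $B$ have only the columns $H^0$ and $H^1$. The class $\delta$ vanishes on the fibres, so its restriction to $S_B$ lies in $H^1(B,R^1\phi_*F)$. Take $a$ homogeneous, of degree $j$. The restriction of $\delta a$ to $W_B$ is the image of $\delta$ under the map on $H^1(B,-)$ induced by
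$$R^1\phi_*F\longrightarrow R^{j+1}\psi_*F,\qquad y\mapsto y\cdot a.$$
By hypothesis $\Pi$ kills the image of this morphism of lisse sheaves. Hence $\Pi(\delta a)$ vanishes on $W_B$.

It therefore comes from a class with support in a finite union $D$ of fibres of $\psi$, and its pairing with $\delta'b$ depends only on the restriction of $\delta'b$ to $D$. Every fibre of $\phi$ is irreducible, so $\delta'$ restricts to zero in its cohomology. Thus $\delta'b$ restricts to zero on $D$.
\end{proof}

\section{Nilpotence and the standard conjectures}

\subsection{The main result}

We write $B(X)$ for the Lefschetz standard conjecture for $X$, with rational coefficients; see Appendix \ref{app}.

\begin{T}\label{thm:main}
Condition {\rm (N)} holds over all ground fields of characteristic $p$ if and only if $B(X)$ holds for all varieties over all such fields.
\end{T}

Either assertion can be tested over a single ground field of infinite transcendence degree, because varieties and cycles descend to finitely generated fields. The theorem will follow by induction from the next statement.

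\begin{Prop}\label{prop:middle}
Assume {\rm (N)} over all ground fields. Let $n\ge2$, and assume $B$ in dimension $n-1$ over all ground fields. Let $X$ be a connected variety of dimension $n$ over $k$, and $L$ the product with an ample class. Then the inverse of $L:H^{n-1}(X)\to H^{n+1}(X)$ is induced by a rational correspondence.
\end{Prop}

The proof occupies the next three subsections. Passing to a multiple of $L$, we embed $X$ so that a general pencil of hyperplane sections is a Lefschetz pencil (\cite{SGA7}, XVII).

\subsection{An auxiliary fibration}

Choose over $k$ a general pencil of curves of bidegree $(2,2)$ on $\bb P^1\times\bb P^1$. It has the following properties.
\begin{itemize}
\item All its members are irreducible, since the reducible or non-reduced curves form a subset of dimension $6$ in $\bb P^8$.
\item Its general member is smooth of genus one. The $j$-invariant is not constant, since every elliptic curve occurs in the linear system.
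\item It has eight distinct base points $(s_j,t_j)$, $1\le j\le8$, and the $s_j$ are distinct. Indeed, these points form a general divisor in a complete linear system of degree $8$ on a smooth member.
\end{itemize}
Let $S$ be the blow-up of the base points, $E_j$ the exceptional curves and $\phi:S\to\bb P^1$ the fibration. Choose $s_0,t_0\in\bb P^1(k)$ different from the $s_j$, respectively the $t_j$. Let $D_1,D_2\subset S$ be the curves $s=s_0$ and $t=t_0$. The fibre class is
\begin{equation}\label{eq:fibre}
\Phi=2D_1+2D_2-E_1-\dots-E_8 .
\end{equation}

Next take four linear forms whose coefficients are algebraically independent over $k$. Let $k_1$ be an algebraic closure of the field they generate over $k$. From now on we work over $k_1$. The first two forms define a Lefschetz pencil $(Y_s)$ on $X$, and the last two a Lefschetz pencil $(Y'_t)$. Denote their total spaces by $g:\mc Y\to\bb P^1$ and $g':\mc Y'\to\bb P^1$, and their sets of critical values by $\Sigma$ and $\Sigma'$. We record:
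\begin{quote}
$(*)$ For $s\ne s'$ and $t\neq t'$ in $\bb P^1(k)$, the hyperplanes defining $Y_s$, $Y_{s'}$, $Y'_t$, $Y'_{t'}$ are jointly generic over $k$.
\end{quote}
In particular $\Sigma$ and $\Sigma'$ do not meet $\bb P^1(k)$. Put
$$W=(\mc Y\times\mc Y')\times_{\bb P^1\times\bb P^1}S,\qquad Z_j=Y_{s_j}\times Y'_{t_j}.$$
Then $W$ is the blow-up of $\mc Y\times\mc Y'$ along the smooth fibres $Z_j$. It is a variety of dimension $2n$ mapping to $X\times X$, and the inverse image of $E_j$ is $Z_j\times\bb P^1$.

Let $K=k_1(\bb P^1)$ be the function field of the base of $\phi$, and $f:V\to C$ the generic fibre of $W\to S$ over this base. The curve $C$ avoids $\Sigma\times\Sigma'$, which contains no base point. Its two projections are \'etale over $\Sigma$ and $\Sigma'$ respectively. Indeed, this is an open condition, and it holds for a smooth member defined over $k$: the projections of that curve of genus one are separable and branched only over $\bb P^1(k)$. Locally, $V$ is therefore smooth over $\mc Y$ or over $\mc Y'$. Thus $V$ is smooth, of dimension $m=2n-1$. The section $E_1$ gives a point $x_1\in C(K)$ with fibre $Z_1$.

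\subsection{Construction of a projector}

Let $\op{pr}$ be the K\"unneth projection of $H^{2n-2}(X\times X)$ onto $H^{n-1}(X)\otimes H^{n-1}(X)$. It is not assumed to be algebraic.

\begin{TL}\label{lem:epsilon}
There is a self-correspondence $\varepsilon$ of $V$ of degree zero, defined over $K$, such that for all $a\in H^{2n-2}(X\times X)$ and $y\in H^1(C_{\ov K})$,
$$\varepsilon(a|_V)|_{Z_1}=\op{pr}(a)|_{Z_1},\qquad\varepsilon(y\cdot a|_V)=0 .$$
\end{TL}

\begin{proof}
Let $\Gamma=\op{Aut}(\ov K/K)$. Both conditions are preserved by averaging over $\Gamma$-conjugates. It is therefore enough to find $\varepsilon$ over a finite extension of $K$, push it forward and divide by the degree. We work over $\ov K$.

\emph{Step 1: a summand with cohomology in three degrees.}
By the hypothesis in dimension $n-1$ and Lemma \ref{lem:kleiman}, the K\"unneth projector of degree $n-1$ of the geometric generic fibre of $g$ is algebraic. Averaging and taking the closure, we obtain a relative correspondence $\varpi$ on $\mc Y$ over $\bb P^1$.

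Put $\mc R^i=R^ig_*F$. The vanishing cycles of a Lefschetz pencil are concentrated in degree $n-1$ (\cite{SGA7}, XV). So for $i\ne n$ the sheaf $\mc R^i$ has no non-zero subsheaf with finite support, and its endomorphisms are determined by the generic stalk. Hence $\varpi$ is the identity on $\mc R^{n-1}$ and zero on $\mc R^i$ for $i\ne n-1,n$. On $\mc R^n$ its image is supported on $\Sigma$. Define $\varpi'$ and $\mc R'^{\,i}$ in the same way from $g'$.

The pullback of $\varpi\times\varpi'$ to $C$ is a relative correspondence $Q$ on $V$. It acts by $\varpi\otimes\varpi'$ on
$$R^if_*F=\bigoplus_{r+r'=i}\mc R^r|_C\otimes\mc R'^{\,r'}|_C.$$
For $i=m-1$ its image is $\mc F=\mc R^{n-1}|_C\otimes\mc R'^{\,n-1}|_C$. For $i=m$ its image has finite support. For all other $i$ it is zero; when $i=2n$ this is because $C$ avoids $\Sigma\times\Sigma'$.

Let $q$ be the projector of $H(V_{\ov K})$ onto the generalized eigenspace of $Q$ for the eigenvalue $1$. It is a polynomial in $Q$, so it defines a summand $M_q$ of $h(V_{\ov K})$. By the Leray spectral sequence of $f$, the cohomology of $M_q$ lies in degrees $m-1$, $m$, $m+1$. Moreover $H^{m-1}(M_q)$ and $H^{m+1}(M_q)$ are $\Gamma$-equivariant subquotients of $H^0(C_{\ov K},\mc F)$ and $H^2(C_{\ov K},\mc F)$.

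Near each point of $C$ one factor of $\mc F$ is lisse, so $\mc F$ has no non-zero sections with finite support. Thus $H^0(C_{\ov K},\mc F)$ embeds in the stalk $\mc F_{x_1}$, while $H^2(C_{\ov K},\mc F)$ is a quotient of that stalk. As $Z_1$ is defined over $k_1$, the group $\Gamma$ acts trivially on $\mc F_{x_1}\subset H(Z_1)$. It therefore acts trivially on $H^{m\pm1}(M_q)$. Finally, $Q$ induces on $H(Z_1)$ the projector onto $H^{n-1}\otimes H^{n-1}$, so
\begin{equation}\label{eq:q}
q(a|_V)|_{Z_1}=\op{pr}(a)|_{Z_1}.
\end{equation}

\emph{Step 2: monodromy.}
Let $\mathbf G$ be the identity component of the Zariski closure of the image of $\Gamma$ in $\op{GL}(H(V_{\ov K}))$. A cycle class on a power of $V_{\ov K}$ is fixed by an open subgroup of $\Gamma$, hence by $\mathbf G$. Since the $j$-invariant of $C$ is not constant, $\mathbf G$ acts on $H^1(C_{\ov K})\subset H^1(V_{\ov K})$ through the full group $\op{SL}_2$ (\cite{Weil}, 3.5.5). Choose a cocharacter $\mu$ of $\mathbf G$ whose two weights on $H^1(C_{\ov K})$ are non-zero. It induces an admissible cocharacter on every summand of $h(V_{\ov K})$, and it is trivial on $H^{m\pm1}(M_q)$.

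\emph{Step 3: rigidity.}
Write $M_q$ as a direct sum of indecomposable motives. Let $\varepsilon$ be $q$ followed by the projector onto the sum of those summands whose cohomology is not concentrated in degree $m$. Then $\varepsilon=q$ on $H^{m-1}$, and (\ref{eq:q}) gives the first condition. By Proposition \ref{prop:rigidity}, applied over $\ov K$, the cocharacter $\mu$ is trivial on the image of $\varepsilon$. The class $a|_V$ is fixed by $\mu$, so $y\cdot a|_V$ is a sum of vectors of non-zero weight. Since $\varepsilon$ commutes with $\mu$, it kills these vectors.
\end{proof}

\subsection{Inverting the Lefschetz operator}

\begin{proof}[Proof of Proposition \ref{prop:middle}]
Let $\Pi$ be the closure of $\varepsilon$ in $W\times_{\bb P^1}W$. For a divisor class $D$ on $S$ and $1\le r\le 8$, define a bilinear form on $H^{2n-2}(X\times X)$ by
$$[D,r](a,b)=\langle\Pi(Da),E_rb\rangle .$$
The inclusion $\iota_r:Z_r\to X\times X$ satisfies $\iota_{r*}\iota_r^*=L\otimes L$. Lemma \ref{lem:height}(a) and Lemma \ref{lem:epsilon} give
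$$[\Phi,1](a,b)=\int_{Z_1}\op{pr}(a)\,b=\langle(L\otimes L)\op{pr}(a),b\rangle.$$
Lemma \ref{lem:height}(b), with $\delta=E_1-E_2$ and $\delta'=E_1-E_3$, gives
$$[E_1,1]=[E_2,1]+[E_1,3]-[E_2,3].$$
Substituting in (\ref{eq:fibre}), we find
\begin{equation}\label{eq:key}
[\Phi,1]=2[D_1,1]+2[D_2,1]-\sum_{j=2}^8[E_j,1]-[E_2,1]-[E_1,3]+[E_2,3].
\end{equation}
No term $[E_r,r]$ occurs on the right. This is what allows us to use Lemma \ref{lem:generic}.

Consider a term $[D,r]$ on the right of (\ref{eq:key}). According as $D$ is $D_1$, $D_2$ or $E_j$, put
$$A=Y_{s_0}\times X,\qquad A=X\times Y'_{t_0},\qquad A=Y_{s_j}\times X.$$
The inverse image of $D$ in $W$ is smooth, and its map to $X\times X$ factors through $A$. Hence $a\mapsto Da$ is restriction to $A$ followed by a correspondence from $A$ to $W$. Compose that correspondence with $\Pi$, restrict to $Z_r\times\bb P^1$, and push forward to $Z_r$. The result is a correspondence $\gamma$ of degree zero from $A$ to $Z_r$, such that
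$$[D,r](a,b)=\langle\iota_{r*}\gamma(a|_A),b\rangle.$$

Let $k'\subset k_1$ be the algebraic closure of the field of definition over $k$ of the single hyperplane defining $A$. By $(*)$, the section $Z_r$ is generic over $k'$. Lemma \ref{lem:generic} over $k'$ gives $\iota_{r*}\gamma=(L\otimes L)u$, for a correspondence $u$ of degree zero from $A$ to $X\times X$.

Let $Y$ be the disjoint union of $Y_{s_0},\dots,Y_{s_8}$ and $Y'_{t_0}$, and $\sigma:h(X)\to h(Y)$ the restriction. Summing the terms of (\ref{eq:key}), we obtain an endomorphism of $h(X\times X)$ of the form
$$\theta=v\circ(\sigma\otimes1)+v'\circ(1\otimes\sigma)$$
such that $(L\otimes L)\theta=(L\otimes L)\op{pr}$ on $H^{2n-2}(X\times X)$. The operator $L\otimes L$ respects the K\"unneth decomposition, and it is injective on $H^{n-1}\otimes H^{n-1}$ by hard Lefschetz. Therefore
\begin{equation}\label{eq:theta}
\op{pr}\circ\,\theta=\op{pr}\qquad\text{on }H^{2n-2}(X\times X).
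\end{equation}

Numerical motives with rational coefficients are semisimple. So there is a rational correspondence $\rho:h(Y)\to h(X)$ with $\sigma\rho\sigma$ numerically equivalent to $\sigma$. Put $e=1-\rho\sigma$. Then $\sigma e$ is numerically trivial, and so is
$$\theta\circ(e\otimes e)=v\circ(\sigma e\otimes e)+v'\circ(e\otimes\sigma e).$$
By (N) over $k_1$, this operator is nilpotent. By (\ref{eq:theta}),
$$\op{pr}\circ\,\theta\circ(e\otimes e)=(e\otimes e)\circ\op{pr}.$$
Thus $e\otimes e$ is nilpotent on $H^{n-1}(X)\otimes H^{n-1}(X)$, and $e$ is nilpotent on $H^{n-1}(X)$. For large $N$, the rational correspondence $\rho'=(1+e+\dots+e^N)\rho$ satisfies $\rho'\sigma=1$ on $H^{n-1}(X)$.

Transpose this identity. We obtain rational correspondences $\gamma_c$ from $X$ to the components $i_c:Y_c\to X$ of $Y$, such that $\sum_c i_{c*}\gamma_c=1$ on $H^{n+1}(X)$. Each $Y_c$ is a hyperplane section generic over $k$. By Lemma \ref{lem:generic}, $i_{c*}\gamma_c=Lu_c$ for a rational self-correspondence $u_c$ of $X$ over $k$. Then $\sum_cu_c$ induces the inverse of $L$ on $H^{n+1}(X)$.
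\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $B(X)$ holds, the K\"unneth projectors of $X$ are algebraic by Lemma \ref{lem:kleiman}. By the Lefschetz trace formula, $\op{tr}(\nu^r\mid H^i(X))$ is then, up to sign, the intersection number of $\nu^r$ with a cycle. If $\nu$ is numerically trivial these traces vanish for $r\ge 1$, so $\nu$ is nilpotent. This is Jannsen's argument.

Conversely assume (N). We prove $B(X)$ by induction on $n=\dim X$, over all ground fields at once. It is clear for $n\le1$, and we may take $X$ connected. By Lemma \ref{lem:kleiman} it suffices to find, for each $0\le i<n$, a rational correspondence $u$ such that $L^{n-i}u=L^{n-i-1}$ on $H^{i+2}(X)$.

For $i=n-1$ this is Proposition \ref{prop:middle}. For $i<n-1$, let $\iota:Z\to X$ be a generic linear section of dimension $i+1$. By induction, the inverse of $L:H^i(Z)\to H^{i+2}(Z)$ is induced by a rational correspondence $\lambda$. Lemma \ref{lem:generic}, applied to $\lambda\iota^*$, gives a rational $u$ with $L^{n-i-1}u=\iota_*\lambda\iota^*$. On $H^{i+2}(X)$ we then have
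$$L^{n-i}u=\iota_*L\lambda\iota^*=\iota_*\iota^*=L^{n-i-1},$$
as required.
\end{proof}

\subsection{Some consequences}

Let $z$ be a rational cycle on a variety $X$ over $k$. A \emph{model} of $(X,z)$ consists of a regular finitely generated subring $R\subset k$ containing $1/\ell$, a smooth projective $R$-scheme extending $X$, and a cycle extending $z$. Restricting to the geometric fibre at a closed point of $\op{Spec}R$ gives a \emph{reduction} of $z$. Its cohomology class corresponds to that of $z$ under smooth proper base change.

\begin{Cor}\label{cor:special}
Suppose that every model of every numerically trivial rational cycle, over every ground field of characteristic $p$, has at least one numerically trivial reduction. Then $B(X)$ holds for all varieties in characteristic $p$.
\end{Cor}

\begin{proof}
Let $\nu$ be a numerically trivial rational self-correspondence of $X$ of degree zero. Extend it to the square of a model of $X$, and choose a numerically trivial reduction. Over the algebraic closure of a finite field the K\"unneth projectors are algebraic, by Katz and Messing \cite{KM}. The trace argument above shows that the reduction acts nilpotently on cohomology, and hence so does $\nu$. Thus (N) holds and Theorem \ref{thm:main} applies.
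\end{proof}

\begin{Cor}\label{cor:zero}
For smooth projective complex varieties, the following statements are equivalent, each being asserted for all varieties, cycles or motives.
\begin{description}
\item[(a)] The Lefschetz and K\"unneth standard conjectures hold.
\item[(b)] Homological and numerical equivalence coincide.
\item[(c)] All reductions of a numerically trivial cycle are numerically trivial.
\item[(d)] Numerically trivial self-correspondences of degree zero act nilpotently on cohomology.
\item[(e)] The determinant functors $\det H^i$ factor through numerical motives.
\item[(f)] The Betti numbers of a motive depend only on its numerical motive.
\item[(g)] $\limsup_r(\dim N^*(X^r))^{1/r}=\sum_ib_i(X)$.
\end{description}
\end{Cor}

\begin{proof}
That (a) implies (b) is the classical consequence of the Hodge index theorem \cite{Kleiman}. Homological triviality is preserved by reduction, so (b) implies (c). The proof of Corollary \ref{cor:special} shows that (c) implies (d). By Proposition \ref{prop:N}, statements (d)--(g) are all equivalent to (N) over $\bb C$, hence to (N) over all ground fields of characteristic zero. They imply (a) by Theorem \ref{thm:main} and Lemma \ref{lem:kleiman}.
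\end{proof}

Andr\'e \cite{Andre} proved that the Lefschetz standard conjecture over $\bb C$ implies the variational Hodge conjecture and the Hodge conjecture for abelian varieties. Both therefore follow from any one of (c)--(g).

\appendix
\section{The Lefschetz operator}\label{app}

Let $X$ be a variety of dimension $n$, and $L$ the product with an ample class. The hard Lefschetz theorem (\cite{Weil}, 4.1.1) says that $L^{n-i}:H^i(X)\to H^{2n-i}(X)$ is bijective for $i\le n$. For $x$ primitive of degree $i$, put $\Lambda x=0$ and $\Lambda L^jx=L^{j-1}x$ for $1\le j\le n-i$. The conjecture $B(X)$ asserts that $\Lambda$ is induced by a rational correspondence. The following is contained in \cite{Kleiman}, \S2.

\begin{TL}\label{lem:kleiman}
The conjecture $B(X)$ holds if and only if, for each $0\le i<n$, some rational correspondence $u_i$ satisfies $L^{n-i}u_i=L^{n-i-1}$ on $H^{i+2}(X)$. In that case the K\"unneth projectors $\pi^i$ are induced by rational correspondences.
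\end{TL}

\begin{proof}
The equation says that $u_i$ agrees with $\Lambda$ on $H^{i+2}$, so the condition is necessary. Conversely, given $u_i$, its transpose agrees with $\Lambda$ on $H^{2n-i}$. Thus $\Lambda$ is induced by a rational correspondence in each separate degree. Composing these, we obtain a rational correspondence $\vartheta_i$ that agrees on $H^{2n-i}$ with $\Lambda^{n-i}$, the inverse of $L^{n-i}$. For $i<n$,
$$\pi^i=\vartheta_i\Big(1-\sum_{j>2n-i}\pi^j\Big)L^{n-i}\Big(1-\sum_{j<i}\pi^j\Big),$$
and $\pi^{2n-i}$ is the transpose of $\pi^i$. By induction all $\pi^i$ with $i\ne n$ are rational correspondences, and hence so is $\pi^n$. Using these projectors, the separate degrees of $\Lambda$ can be assembled into one rational correspondence.
\end{proof}

\end{document}
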